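\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{claim}[1]{\par\medskip\noindent\underline{Claim #1:}\ }{\par\smallskip}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\ }{\hfill$\blacksquare$\par\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Dehn Twist Relations in the Kernel of Symplectic Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

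\begin{abstract}
We show that symplectic monodromy fails to be faithful in every dimension. For each $n\ge2$ and each isolated singularity $f:(\C^n,0)\to(\C,0)$ of multiplicity at least $4$, the homomorphism from the fundamental group of the discriminant complement to the symplectic mapping class group of the Milnor fiber has a nonabelian free group in its kernel. The same holds for smooth hypersurfaces of degree $d\ge5$ in $\CP^n$, and in particular for the quintic threefold. The relations come from a circle action whose monodromy is trivial on a hypersurface but nontrivial on its complement.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1995, Arnold \cite{Ar} observed that the monodromy of an isolated hypersurface singularity $f:(\C^n,0)\to(\C,0)$ preserves the symplectic structure of the Milnor fiber $M_f$. Let $\Gamma_f$ be the fundamental group of the complement of the discriminant in a versal deformation of $f$. One obtains the \emph{symplectic monodromy}
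\[
\rho_f:\Gamma_f\longrightarrow\pi_0\Symp_c(\widehat M_f),
\]
which sends each meridian of the discriminant to a right-handed Dehn twist along a Lagrangian sphere. The \emph{faithfulness problem} asks whether $\rho_f$ is injective, that is, whether all relations among these twists already hold in the discriminant complement.

For $n=2$ this is a question of Sullivan \cite{AC}. The answer is yes in types $A$ and $D$ by Perron--Vannier \cite{PV}, and no in type $E$ by Wajnryb \cite{Wa}. Portilla Cuadrado and Salter \cite{PS} showed that it is no whenever $f$ is not of type $A$ or $D$ and $M_f$ has genus at least $7$.

For $n\ge3$ the evidence has pointed the other way. Khovanov and Seidel \cite{KS} proved injectivity in type $A$, and Wu \cite{Wu} proved that $\rho_f$ is an isomorphism for surfaces of that type. By Brav--Thomas \cite{BT} and Qiu--Woolf \cite{QW}, injectivity holds for all simple singularities, so Wajnryb's relation disappears in higher dimensions; see Keating \cite{Ke}. To our knowledge, no singularity with $n\ge3$ was known for which $\rho_f$ has a kernel.

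There is a projective version of the problem. If $U$ is the space of smooth hypersurfaces $X$ in a linear system, one compares $\pi_1(U)$ with $\pi_0\Symp(X)$; see Dolgachev--Libgober \cite{DL} for the former group and Donaldson \cite{Do} for the symplectic viewpoint. Carlson and Toledo \cite{CT} showed that, apart from a few exceptions, the action of $\pi_1(U)$ on the \emph{homology} of a hypersurface in $\CP^n$ has a large kernel. Symplectic monodromy is much finer, and Sheridan and Smith \cite{SS} proved that it is injective for certain families of K3 surfaces.

Our argument resembles the method of Acu and Avdek \cite{AA}; see also Seidel \cite{Se1}. They describe the monodromy of one loop in two ways. A circle action makes it a fibered Dehn twist, a Lefschetz fibration expresses it through vanishing cycles, and the comparison yields a relation. Their circle action is that of a homogeneous polynomial. We use instead the rotation of the normal bundle of a quadric $\{Q=0\}$, which appears in the loop of quartic polynomials
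\[
P_s=Q^2+s^2F,\qquad |s|=\text{a small constant}.
\]
Informally, the fibered twist now takes place along the boundary of a tube around the quadric, while the hypersurface $\{P_s=0\}$ lies inside the tube. Thus vanishing spheres return to themselves, but their thimbles do not. This leads to the following theorems.

\begin{theorem}\label{local}
Let $n\ge2$, and let $f:(\C^n,0)\to(\C,0)$ have an isolated singularity of multiplicity at least $4$. Then the kernel of $\rho_f$ contains a nonabelian free group.
\end{theorem}

\begin{theorem}\label{global}
Let $Z$ be a connected complex projective manifold of dimension $n\ge2$ with a K\"ahler form $\omega$. Let $L$ be a very ample line bundle, let $d\ge5$, and let $U\subset|L^d|$ be the space of smooth divisors. Then, for $X\in U$, the kernel of
\[
\pi_1(U)\longrightarrow\pi_0\Symp(X,\omega|_X)
\]
contains a nonabelian free group.
\end{theorem}

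For $Z=\CP^n$, the kernel survives in the moduli space.

\begin{corollary}\label{moduli}
For $n\ge2$ and $d\ge5$, the kernel of symplectic monodromy on the orbifold fundamental group of the moduli space of smooth degree $d$ hypersurfaces in $\CP^n$ contains a nonabelian free group.
\end{corollary}

For quartic curves and quartic surfaces a kernel is known, and it has a simple explanation: quartics specialize smoothly to double covers of quadrics, which are missing from the moduli space of hypersurfaces. See \cite{Ha} for curves. No such explanation applies to the quintic threefold, whose smooth projective specializations are again quintics \cite{OS}.

We also find that a Dehn twist is far from determining the nodal degeneration it comes from.

\begin{corollary}\label{meridians}
In the setting of either theorem, the Dehn twist associated to any meridian of the discriminant is the image of infinitely many distinct meridians.
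\end{corollary}

Two ideas are borrowed. The family $P_s$ and its smooth limit are classical for plane quartics and are due to Mori \cite{Mo} in general. Detecting elements of $\pi_1(U)$ by means of cyclic covers is the method of Carlson and Toledo \cite{CT}; see also Givental \cite{Gi}. What is new is that this family yields a compactly supported relation between Dehn twists, which can be placed near any ordinary quadruple point. We do not treat singularities of multiplicity $2$ or $3$. In particular, we leave open whether $\rho_f$ becomes injective when squares of new variables are added to $f$.

\medskip
\noindent\textbf{Plan of the Paper}
\begin{itemize}
\item Section \ref{prelim} fixes definitions and recalls standard facts.
\item Section \ref{quartics} describes the reflection group attached to a quartic polynomial.
\item Section \ref{proofs} studies the loop $P_s$ from two points of view, derives the relation, and proves the results above.
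\item Section \ref{low} illustrates the construction for $n=1$ and $n=2$.
\end{itemize}

\section{Preliminaries}\label{prelim}

Throughout, $\C^n$ carries the standard symplectic form $\omega_0$ and its radial primitive $\beta$. Until Section \ref{low} we assume $n\ge2$.

\begin{definition}\label{defGamma}
Let $B$ be a closed Milnor ball for $f$. Let $\Lambda$ be a small open ball about $0$ in the space of polynomials of degree at most $e$, where $e\ge4$ is so large that $f+\Lambda$ is a versal deformation. The \emph{discriminant group} $\Gamma_f$ is the fundamental group of the set of functions in $f+\Lambda$ whose zero set in $B$ is nonsingular.
\end{definition}

A versal deformation is the product of a miniversal one with a smooth factor, so this is the usual group. The nonsingular zero sets in $B$ are Liouville domains, the \emph{Milnor fibers}. The family of their boundaries extends over the contractible set $\Lambda$. Hence parallel transport defines $\rho_f$, with values in the compactly supported symplectic mapping class group of the completion $\widehat M_f$.

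\begin{definition}
A \emph{framed Lagrangian sphere} in a symplectic manifold $W^{2n-2}$ is a Lagrangian embedding of $S^{n-1}$ in the interior of $W$, taken up to the action of $O(n)$. We write $\cL(W)$ for the set of Lagrangian isotopy classes of these.
\end{definition}

The symplectic isotopy class of a Dehn twist depends only on the class of the sphere in $\cL(W)$ \cite[\S16]{Se2}.

\begin{lemma}\label{transport}
If $\{W_b\}$ is a smooth family of Liouville domains, then the sets $\cL(W_b)$ form a local system over the parameter space. A smooth family of framed Lagrangian spheres gives a flat section.
\end{lemma}

\begin{proof}
The negative Liouville flow preserves the Lagrangian condition and moves each compact subset of $\widehat W_b$ into the interior of $W_b$. So $\cL(W_b)=\cL(\widehat W_b)$. By Moser's argument \cite[Proposition 11.8]{CE}, applied with parameters, the completions form a locally trivial family of symplectic manifolds.
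\end{proof}

\begin{definition}
Let $\pi$ be a holomorphic function with nondegenerate critical points and distinct nonzero critical values. A \emph{vanishing path} is a smooth immersed path $\gamma$ from $0$ to a critical value which meets no critical value before its endpoint. The loop $\tau_\gamma$ follows $\gamma$, circles the endpoint counterclockwise, and returns along $\gamma$.
\end{definition}

Suppose that the domain of $\pi$ has a closed $2$-form which is symplectic on the fibers and K\"ahler near the critical points. Where parallel transport is defined, the points that flow into the critical point along $\gamma$ form a compact \emph{thimble}. Its boundary is a framed Lagrangian sphere $V_\gamma\subset\pi^{-1}(0)$. The symplectic Picard--Lefschetz theorem says that the monodromy along $\tau_\gamma$ is the right-handed Dehn twist along $V_\gamma$ \cite[\S16]{Se2}. The thimble is obtained by transporting a local stable manifold. Hence $V_\gamma$ depends only on the data near the thimble, and it varies smoothly with the function, the form and the path.

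\begin{definition}
For a root of unity $q\ne1$, let $\C_q$ be the rank one local system on $\C^*$ with monodromy $q$. For a holomorphic function $P$ on a complex $n$-manifold $A$, the \emph{twisted homology} is
\[
H(A,P;q)=H_n\big(A\setminus P^{-1}(0);\,P^*\C_q\big).
\]
The intersection pairing, multiplied by $i^n$, is a Hermitian form $h$ on this space.
\end{definition}

Inclusions of open sets preserve $h$. For nowhere vanishing functions $a$ and $b$ there is a natural isomorphism
\begin{equation}\label{mult}
(ab)^*\C_q\cong a^*\C_q\otimes b^*\C_q.
\end{equation}
Suppose that $q$ has order $k$ and that $0$ is a regular value of $P$. Then $H(A,P;q)$ is an eigenspace of the deck group on the middle homology of the cyclic cover $\{z^k=P\}\subset A\times\C$, and $h$ comes from the intersection form of the cover. Indeed, by the Thom isomorphism, the branch divisor contributes only to the invariant part of the homology.

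We use two standard facts about Milnor fibers \cite[Chapter 2]{AGV}. The radical of the intersection form is the fixed space of the monodromy. For a sum of functions in separate variables, the reduced homology and the monodromy are tensor products (Thom--Sebastiani).

\begin{lemma}\label{node}
Let $q\ne\pm1$ be a root of unity. Let $B_0$ be a small ball about a nondegenerate critical point of $P$ with critical value $c_0$. For $c\neq c_0$ close to $c_0$, the space $H(B_0,P-c;q)$ is a line on which $h\ne0$. As $c$ circles $c_0$, its monodromy is $(-1)^nq$.
\end{lemma}

\begin{proof}
The cyclic cover is the Milnor fiber of $y_1^2+\dots+y_n^2-z^k$. By Thom--Sebastiani, each nontrivial character of the deck group occurs once. On our eigenspace, each $y_j^2$ contributes a factor $-1$ to the monodromy and $z^k$ contributes $q$. Since $(-1)^nq\ne1$, this line is not in the radical. It is $h$-orthogonal to the other eigenspaces, so $h$ is nonzero on it.
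\end{proof}

\section{Reflection Groups for Quartic Polynomials}\label{quartics}

\subsection{Setup}
Fix an integer $k\ge5$ and put $q=e^{2\pi i/k}$, so that $q^4\ne1$. Call a quartic form \emph{nonsingular} if its only critical point is the origin. Let $\cP$ be the space of polynomials $P$ of degree $4$ on $\C^n$ whose leading form $g$ is nonsingular and for which $0$ is a regular value. It is Zariski open in a vector space, hence connected. Write $X_P=P^{-1}(0)$.

As $r\to\infty$, the polynomials $r^{-4}P(rx)$ converge to $g$. It follows that $|dP(x)|\ge C|x|^3$ for large $|x|$, with $C>0$, and that $X_P$ is transverse to all large spheres. Both statements hold locally uniformly in $P$. The first shows that parallel transport for $P:\C^n\to\C$ does not escape to infinity. The second shows that the part of $X_P$ in a large ball is a Liouville domain, and that the pair $(\C^n,X_P)$ is a collar outside that ball. Therefore
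\[
\cL_P=\cL(X_P)\qquad\text{and}\qquad H_P=H(\C^n,P;q)
\]
can be computed in any sufficiently large ball, and both are local systems on $\cP$.

Every $P\in\cP$ has $3^n$ critical points, counted with multiplicity. Let $\cP^\circ\subset\cP$ be the Zariski open set where they are nondegenerate and have distinct critical values. Adding a general affine function to a nonsingular quartic form gives an element of $\cP^\circ$.

\subsection{The Reflection Group}
For $P\in\cP^\circ$, let $\Pi$ be the fundamental group, based at $0$, of the set of regular values of $P$. The map $c\mapsto P-c$ makes $\Pi$ act on $H_P$, preserving $h$. Denote the image by $G$. The next proposition is the affine form of the description in \cite{CT}.

\begin{proposition}\label{reflections}
Let $P\in\cP^\circ$.
\begin{enumerate}
\item The space $H_P$ has dimension $3^n$, and $h$ is nondegenerate.
\item Each vanishing path $\gamma$ determines a line $v_\gamma\subset H_P$ on which $h\ne0$. The loop $\tau_\gamma$ acts by $(-1)^nq$ on $v_\gamma$ and by the identity on $v_\gamma^\perp$.
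\item The lines $v_\gamma$ span $H_P$ and form a single $G$-orbit.
\end{enumerate}
\end{proposition}

\begin{proof}
The polynomial $P-z^k$ is a deformation of the weighted homogeneous polynomial $g-z^k$ by terms of lower weight. So its zero set, which is our cyclic cover, is a Milnor fiber of $g-z^k$. By Thom--Sebastiani, $H_P$ is isomorphic to the reduced homology of $M_g$, and the monodromy of $g-z^k$ acts on it as $qT_g$. Here $T_g$ is the homological monodromy of $g$. It is induced by $x\mapsto ix$, so $T_g^4=1$. Since $q^4\ne1$, the operator $qT_g$ fixes no nonzero vector. This proves (1).

The line $v_\gamma$ is obtained by transporting the line of Lemma \ref{node} along $\gamma$. The monodromy around a critical value is supported near the critical point, so $\tau_\gamma-1$ has image in $v_\gamma$. Since $\tau_\gamma$ preserves $v_\gamma^\perp$ and $v_\gamma\cap v_\gamma^\perp=0$, we get (2).

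The critical points of $P-z^k$ are the points $(x,0)$ with $dP(x)=0$. Their local vanishing homology groups, transported along a distinguished system of paths, span the middle homology of the regular fiber \cite[Chapter 2]{AGV}. Hence the $v_\gamma$ span $H_P$.

Finally, let $\mathcal A$ be the affine space of polynomials with leading form $g$, and put $\Delta=\mathcal A\setminus\cP$. The hypersurface $\Delta$ is irreducible, being the image of the affine bundle $\{(x,P'):P'(x)=0,\ dP'(x)=0\}$ over $\C^n$. Forgetting the constant term is a finite map of degree $3^n$ on $\Delta$, and the line $\{P-c\}$ meets $\Delta$ in $3^n$ distinct points. By the Zariski--van Kampen theorem, $\Pi$ surjects onto $\pi_1(\mathcal A\setminus\Delta)$. In that group the $\tau_\gamma$ are meridians of an irreducible hypersurface, so they are conjugate. Thus the $v_\gamma$ lie in one $G$-orbit. They fill the orbit, because a vanishing path may be preceded by any loop.
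\end{proof}

\subsection{Normal Subgroups}
The following result is needed only to pass from one element of the kernel to many.

\begin{theorem}[{\cite[Theorem 7.2]{CT}}]\label{density}
Let $(H,h)$ be a nondegenerate Hermitian space of dimension greater than $1$, and let $\lambda\ne\pm1$ be a root of unity. Let $\Sigma$ be a spanning set of vectors, all with $h(v,v)=1$ or all with $h(v,v)=-1$. Suppose that the group generated by the unitary reflections with eigenvalue $\lambda$ in the vectors of $\Sigma$ has $\Sigma$ as an orbit. Then this group is finite or has Zariski dense image in $\mathrm{PU}(h)$.
\end{theorem}

\begin{lemma}\label{normal}
A normal subgroup of $G$ which contains a nonscalar element has Zariski dense image in $\PGL(H_P)$ and contains a nonabelian free group.
\end{lemma}

\begin{proof}
A $G$-invariant subspace is either orthogonal to every $v_\gamma$ or contains one of them. By Proposition \ref{reflections} it is then $0$ or $H_P$, so $G$ is irreducible. It is generated by reflections of order at least $3$. By the Shephard--Todd classification \cite{ST}, an irreducible finite reflection group of rank at least $9$ is a symmetric group or a monomial group. The former has no reflections of order at least $3$, and in the latter all such reflections are diagonal. As $3^n\ge9$, the group $G$ is infinite.

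Apply Theorem \ref{density} to the orbit of a normalized vector in some $v_\gamma$. It follows that $G$ has Zariski dense image in $\PGL(H_P)$. This algebraic group is simple, so every nontrivial normal subgroup of the image is dense as well. The Tits alternative \cite{Ti} now gives a nonabelian free subgroup, which lifts to the given normal subgroup of $G$.
\end{proof}

\section{Proofs of Theorems \ref{local} and \ref{global}}\label{proofs}

We construct a loop in $\cP$ and compute its monodromy on the hypersurface and on the complement. Reading both answers in terms of the Lefschetz fibration $P:\C^n\to\C$ produces the relation.

\subsection{Construction of the Loop}
Put
\[
Q_2=x_1^2+\dots+x_n^2,\qquad Q=Q_2-1,\qquad S=\{Q=0\}\subset\C^n.
\]
Choose a polynomial $F$ of degree $4$, with leading form $F_4$, such that:
\begin{itemize}
\item[(F1)] $dQ_2$ and $dF_4$ are independent on $\{Q_2=F_4=0\}\setminus\{0\}$;
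\item[(F2)] $0$ is a regular value of $F|_S$;
\item[(F3)] $h$ is not identically zero on $H(S\times\C,\,w^2+F(x);\,q)$.
\end{itemize}
To find $F$, note that $x_1|_S$ has a nondegenerate critical point at $(1,0,\dots,0)$. A small general quartic perturbation of $x_1$ satisfies (F1) and still has a nondegenerate critical point on $S$. Subtract a regular value close to the corresponding critical value. Then (F2) holds, and (F3) follows from Lemma \ref{node}.

Write $E=w^2+F(x)$. For $s\in\C$ define
\[
A_s=\{(x,w)\in\C^{n+1}:Q(x)=sw\},\qquad Y_s=A_s\cap\{E=0\}.
\]
Then $A_0=S\times\C$. For $s\ne0$, projection to $x$ identifies $A_s$ with $\C^n$, and
\begin{equation}\label{scale}
s^2E|_{A_s}=Q^2+s^2F=:P_s .
\end{equation}
In particular $Y_s\cong X_{P_s}$.

\begin{lemma}\label{infinity}
There is $s_0>0$ such that $Y_s$ is cut out transversally for $|s|\le s_0$, and $P_s\in\cP$ for $0<|s|\le s_0$. At each point $(x,w)\in Y_s$ with $|x|$ large, $Y_s$ has a tangent vector of the form
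\[
\big(x+O(1),\ 2w+O(|x|)\big),
\]
with constants independent of $s$.
\end{lemma}

\begin{proof}
Give the $x_j$ weight $1$ and $w$ weight $2$. The leading parts of the equations of $Y_s$ are
\begin{equation}\label{cone}
Q_2-sw=0,\qquad w^2+F_4=0.
\end{equation}
A nonzero solution has $x\ne0$. For $s=0$ the two differentials are independent at such a solution: this is clear if $w\ne0$, and it is (F1) if $w=0$. By homogeneity and compactness, the same holds for all small $s$.

For $(x,w)\in Y_s$ with $r=|x|$ large, pass to the coordinates $(x',w')=(x/r,w/r^2)$. The point then lies in a fixed compact set on which $|x'|=1$. The rescaled equations differ from \eqref{cone} by $O(1/r)$ in $C^1$, so their differential is uniformly surjective. By Euler's identity, it sends the vector $(x',2w')$ to $O(1/r)$. A correction of size $O(1/r)$ therefore makes this vector tangent. Undoing the rescaling gives the stated form.

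This also proves transversality for large $|x|$. On the remaining compact region, it holds at $s=0$ by (F2), hence for small $s$. Finally, for $s\ne0$, eliminating $w$ shows that $0$ is a regular value of $P_s$ and that its leading form $Q_2^2+s^2F_4$ is nonsingular.
\end{proof}

Let $m$ be the loop $\theta\mapsto P_{s_1e^{i\theta}}$, $0\le\theta\le2\pi$. Its free homotopy class in $\cP$ does not depend on $s_1\in(0,s_0]$.

\subsection{The View from the Hypersurface}

\begin{claim}{1}
The loop $m$ has trivial monodromy in the local system $\cL_P$.
\end{claim}

\begin{claimproof}
For $t\in[0,1]$ put
\[
\varphi_t=|x|^2+t\sqrt{1+|w|^2}.
\]
This function is strictly plurisubharmonic on $\C^{n+1}$ if $t>0$. The function $\varphi_0$ is strictly plurisubharmonic on $Y_s$ if $s\ne0$. On $Y_s$ we have $|w|^2=|F(x)|$, so $|x|^2\le\varphi_t\le C(1+|x|^2)$.

The derivative of $\varphi_t$ along the tangent vector of Lemma \ref{infinity} is
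\[
2|x|^2+O(|x|)+t\,\frac{2|w|^2+O(|w||x|)}{\sqrt{1+|w|^2}}\ \ge\ 2|x|^2-O(|x|).
\]
Hence, for one large constant $K$, the sets $W_{s,t}=Y_s\cap\{\varphi_t\le K\}$ are Liouville domains for the forms $-\frac14d\varphi_t\circ J$, for all $|s|\le s_0$ and $t\in[0,1]$ with $(s,t)\ne(0,0)$.

For $t=0$ the form is $\beta$, and the circle $\{|s|=s_1,\ t=0\}$ gives the family defining $\cL_P$ along $m$. This circle is homotopic to $\{|s|=s_1,\ t=1\}$, which bounds the disk $\{|s|\le s_1,\ t=1\}$. The claim follows from Lemma \ref{transport}.
\end{claimproof}

\subsection{The View from the Complement}
Near $S$, the function $Q=sw$ is a normal coordinate, and varying the argument of $s$ rotates it. Away from $S$, the polynomial $P_s$ hardly changes. The two regions give two different eigenvalues.

\begin{claim}{2}
The monodromy of $m$ in the local system $H_P$ has both $1$ and $q^2$ as eigenvalues. In particular, it is not scalar.
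\end{claim}

\begin{claimproof}
We begin away from $S$. Since $q^2\ne\pm1$, Lemma \ref{node} applies to $Q_2$ with $q^2$ in place of $q$. After rescaling $x$, it gives a class $u\in H(\C^n,Q;q^2)$ with $h(u,u)\ne0$. Represent $u$ by a cycle in a relatively compact open subset $O$ of $\C^n\setminus S$. For all small $s$ we have $|P_s/Q^2-1|<1$ on $O$. Thus, on $O$,
\[
P_s^*\C_q\cong(Q^2)^*\C_q=Q^*\C_{q^2},
\]
and this isomorphism is continuous over a whole disk of parameters $s$. The same cycle therefore defines a single-valued flat section of $H_{P_s}$ along $m$, provided $s_1$ is small. This section is nonzero because its self-intersection is nonzero. Hence $1$ is an eigenvalue.

Next we work near $S$. By (F3) there is a class $u'\in H(A_0,E;q)$ with $h(u',u')\ne0$. Since $dQ\ne0$ on $S$, the projection
\[
\{(x,w,s):Q=sw,\ E\ne0\}\longrightarrow\C,\qquad(x,w,s)\longmapsto s,
\]
is a submersion along $s=0$. So a relatively compact neighborhood of a cycle representing $u'$ extends to a trivial family over a small disk. We obtain single-valued flat classes $u'_s\in H(A_s,E;q)$ with nonzero self-intersection. By \eqref{scale} and \eqref{mult}, over the circle $|s|=s_1$ there is an isomorphism of local systems
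\[
H_{P_s}\cong H(A_s,E;q)\otimes(s^2)^*\C_q .
\]
The second factor has monodromy $q^2$. Hence $u'_s$ gives an eigenvector with eigenvalue $q^2$.
\end{claimproof}

\subsection{Comparing the Two Views}

\begin{proposition}\label{relation}
For every $P\in\cP^\circ$ there are vanishing paths $\gamma,\gamma'$ such that $V_\gamma$ and $V_{\gamma'}$ are isotopic as framed Lagrangian spheres in $X_P$, but $v_\gamma\ne v_{\gamma'}$. The element
\[
\kappa=\tau_\gamma\tau_{\gamma'}^{-1}\in\Pi
\]
acts on $H_P$ by a nonscalar operator.
\end{proposition}

\begin{proof}
The complement of $\cP^\circ$ in $\cP$ has real codimension at least $2$. So $m$ is freely homotopic in $\cP$ to a smooth loop in $\cP^\circ$ based at $P$. By Claims 1 and 2, this loop acts trivially on $\cL_P$ and acts on $H_P$ by a nonscalar isometry $T$.

Along the loop the critical values stay distinct and nonzero. Extend their motion to a compactly supported isotopy of $\C$ fixing $0$. It carries each vanishing path $\gamma$ of $P$ through a family of vanishing paths to another vanishing path $\gamma'$ of $P$. Along this family the spheres and the lines give flat sections. Therefore
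\[
[V_{\gamma'}]=[V_\gamma]\in\cL_P,\qquad v_{\gamma'}=Tv_\gamma .
\]

Suppose that $Tv_\gamma=v_\gamma$ for all $\gamma$. Then $T$ commutes with each reflection $\tau_\gamma$, so its eigenspaces are $G$-invariant. One of these eigenspaces contains a line $v_\gamma$. By Proposition \ref{reflections}(3) it is all of $H_P$, a contradiction. Hence $v_\gamma\ne v_{\gamma'}$ for some $\gamma$.

For this choice $\kappa$ acts nontrivially. It fixes $v_\gamma^\perp\cap v_{\gamma'}^\perp\ne0$ pointwise, so it is not scalar.
\end{proof}

\subsection{Placing the Relation at a Quadruple Point}
We treat the two theorems together.
\begin{itemize}
\item In the \emph{local case}, $(Z,\omega)=(B,\omega_0)$, the bundle $L$ is trivial, and $k=5$. Let $\cU$ be the set of functions in $f+\Lambda$ with nonsingular zero set.
\item In the \emph{projective case}, $Z$, $\omega$ and $L$ are as in Theorem \ref{global}, and $k=d$. Let $\cU$ be the set of sections of $L^d$ transverse to the zero section.
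\end{itemize}

In each case we choose a section $\sigma$ of $L^k$ whose zero set is nonsingular except at one point $p$, where
\[
\sigma=g+R,\qquad g\text{ a nonsingular quartic form},\qquad R=O(|x|^5).
\]
In the local case, take $p=0$ and let $\sigma\in f+\Lambda$ be the sum of $f$ and a small general quartic form. This works by Sard's theorem, because $f$ has multiplicity at least $4$ and the quartic forms have no common zero other than $0$.

In the projective case, choose any $p$. Choose sections $e_0,\dots,e_n$ of $L$ such that the $x_j=e_j/e_0$ are coordinates centered at $p$ in which $\omega(p)=\omega_0$. Trivialize $L$ near $p$ by $e_0$. Let $\sigma$ be a general section of $L^d$ vanishing to order $4$ at $p$. Such sections have no other base point and realize all quartic forms at $p$, so Bertini's theorem applies. Note that, in this trivialization, polynomials in $x$ of degree at most $d$ extend to global sections.

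Choose $P\in\cP^\circ$ with leading form $g$, and take $\gamma,\gamma',\kappa$ from Proposition \ref{relation}. Let $D\subset\C$ be a closed disk whose interior contains both paths and all critical values of $P$. For $\delta>0$ and $c\in D$ put
\[
\sigma_c=R(x)+\delta^4\big(P(x/\delta)-c\big).
\]
The difference $\sigma_c-\sigma$ is a polynomial of degree at most $3$ with coefficients $O(\delta)$. Thus $\sigma_c$ is a global section close to $\sigma$. In the coordinates $y=x/\delta$ we have
\[
\delta^{-4}\sigma_c=P^\delta(y)-c,\qquad P^\delta(y)=P(y)+\delta^{-4}R(\delta y).
\]
Let $\omega^\delta$ be the form $\delta^{-2}\omega$ written in these coordinates. On any fixed ball $B_K=\{|y|\le K\}$, the pair $(P^\delta,\omega^\delta)$ extends smoothly to $\delta=0$, where it equals $(P,\omega_0)$.

\begin{proposition}\label{implant}
For small $\delta$, the family $\sigma_c$ defines a homomorphism $j:\Pi\to\pi_1(\cU)$ with the following properties.
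\begin{enumerate}
\item The symplectic monodromy of $j(\kappa)$ is trivial.
\item The kernel of $j$ acts trivially on $H_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first locate the singular members of the family. There are $C,r_0>0$ with $|d\sigma|\ge C|x|^3$ for $|x|\le r_0$. On the other hand,
\[
|d\sigma_c-d\sigma|=O(\delta|x|^2+\delta^2|x|+\delta^3).
\]
So, for a large $K$ independent of $\delta$, the function $\sigma_c$ has no critical point with $K\delta\le|x|\le r_0$. Outside $\{|x|<r_0\}$, its zero set is nonsingular for small $\delta$, by compactness.

Enlarge $K$ so that the interior of $B_K$ contains the critical points of $P$, the thimbles of $\gamma$ and $\gamma'$, and an isotopy from $V_\gamma$ to $V_{\gamma'}$. We also require that the hypersurfaces $\{P=c\}$, $c\in D$, be transverse to all spheres of radius at least $K$. For small $\delta$, the function $P^\delta$ has exactly $3^n$ critical points in $B_K$. They are nondegenerate, and their critical values are close to those of $P$. The section $\sigma_c$ lies in $\cU$ exactly when $c$ is not one of these values. Following the critical values from $\delta=0$ identifies the fundamental group of their complement in $D$ with $\Pi$. This defines $j$, and it also deforms $\gamma$ and $\gamma'$ to vanishing paths for $P^\delta$.

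(1) Give the total space $\{(x,c)\in Z\times D:\sigma_c(x)=0\}$ the pullback of $\omega$. Its part over $B_K$ is the graph of $P^\delta$ over $(P^\delta)^{-1}(D)$, and there the symplectic connection is that of $(P^\delta,\omega^\delta)$. Hence the two thimbles remain in $B_K$. Their boundaries $V_\gamma^\delta$ and $V_{\gamma'}^\delta$ depend smoothly on $\delta\ge0$.

Let $W=X_P\cap B_K$. A compact neighborhood of $W$ in $X_P$ embeds in $\{P^\delta=0\}$ by maps which depend smoothly on $\delta$ and start at the inclusion. The forms $\omega^\delta$ have primitives on a slightly larger ball, also depending smoothly on $\delta$. Moser's argument, whose flow exists on $W$ for a short time, therefore gives a smooth family of symplectic embeddings
\[
\psi_\delta:(W,\omega_0)\longrightarrow(\{P^\delta=0\},\omega^\delta),\qquad\psi_0=\text{inclusion}.
\]
As $\delta$ varies, $\psi_\delta^{-1}(V_\gamma^\delta)$ is an isotopy of framed Lagrangian spheres in $W$ starting at $V_\gamma$. The same holds for $\gamma'$. Since $V_\gamma$ and $V_{\gamma'}$ are isotopic in $W$, the spheres $V^\delta_\gamma$ and $V^\delta_{\gamma'}$ are isotopic in $\{\sigma_0=0\}$. By the Picard--Lefschetz theorem, $j(\tau_\gamma)$ and $j(\tau_{\gamma'})$ have the same symplectic monodromy.

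(2) The middle homology groups of the cyclic covers $\{z^k=\sigma'\}\subset L$, for $\sigma'\in\cU$, form a local system on $\cU$. Let $\mathcal H$ be its eigenspace corresponding to $q$.

The spaces $H(\operatorname{int}B_K,P^\delta-c;q)$ form a local system over the pairs $(\delta,c)$ with $\delta\ge0$ small and $c\in D$ a regular value of $P^\delta$. For fixed $\delta$, its monodromy representation is therefore that of $\Pi$ on $H_P$. The inclusion of $\{|x|<K\delta\}$ in $Z$ gives a $\Pi$-equivariant map
\[
H_P\longrightarrow\mathcal H_{\sigma_0}
\]
which preserves the Hermitian forms. It is injective by Proposition \ref{reflections}(1). Since $\Pi$ acts on the target through $j$, the kernel of $j$ acts trivially on $H_P$.
\end{proof}

\subsection{Proofs of the Theorems}
Let $N\subset\Pi$ be the normal closure of $\kappa$. By Proposition \ref{implant}(1), the subgroup $j(N)$ has trivial symplectic monodromy. By Proposition \ref{relation} and Lemma \ref{normal}, there are $a,b\in N$ whose images in $G$ freely generate a free group. By Proposition \ref{implant}(2), the elements $j(a)$ and $j(b)$ freely generate a free subgroup of $\pi_1(\cU)$.

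In the local case $\pi_1(\cU)=\Gamma_f$, which proves Theorem \ref{local}.

In the projective case, $\cU\to U$ is a principal $\C^*$-bundle. The kernel of $\pi_1(\cU)\to\pi_1(U)$ is therefore central, and it meets a nonabelian free subgroup trivially. This proves Theorem \ref{global}. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{moduli}]
The orbifold fundamental group of $U/\PGL_{n+1}(\C)$ is the quotient of $\pi_1(U)$ by the image of the finite group $\pi_1(\PGL_{n+1}(\C))$. For the Fubini--Study form this image has trivial monodromy, since it is represented by loops of projective unitary transformations. So symplectic monodromy descends to the quotient. The free group of Theorem \ref{global} has no torsion, so it injects into the quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{meridians}]
For $\nu\in N$, the meridians $j(\nu\tau_\gamma\nu^{-1})$ all have the same symplectic monodromy. They act on $H_P$ by reflections in the lines $\nu v_\gamma$. There are infinitely many such lines, because $N$ has Zariski dense image in $\PGL(H_P)$. Reflections in different lines are distinct even up to scalars. In the projective case, the kernel of $\pi_1(\cU)\to\pi_1(U)$ acts on $\mathcal H$ by scalars, by \eqref{mult}. So in both cases we obtain infinitely many distinct meridians. The discriminant is irreducible, so all meridians are conjugate, and the statement holds for each of them.
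\end{proof}

\section{The cases $n=1$ and $n=2$}\label{low}

\subsection{The case $n=1$}
This case lies outside the theorems, but it displays the mechanism. The polynomial $P_s=(x^2-1)^2+s^2F(x)$ has two roots near each of the points $a=\pm1$, namely
\[
x=a\pm\tfrac{s}{2}\sqrt{-F(a)}+O(s^2).
\]
Along $m$, each pair makes one full turn. In terms of the standard generators $b_1,b_2,b_3$ of the braid group on four strands,
\[
m=b_1^2b_3^2 .
\]
This is the product of the Dehn twists along two circles which bound a tubular neighborhood of $S=\{\pm1\}$, that is, the fibered twist along the boundary of the tube. It fixes the four roots, which corresponds to Claim 1. The space $H_P$ is the reduced Burau representation, where $m$ has eigenvalues $1,q^2,q^2$, as in Claim 2. An arc joining the two pairs is moved to a different arc with the same endpoints. These arcs play the role of the thimbles in Proposition \ref{relation}.

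\subsection{The case $n=2$}
Here $X_{P_s}$ is a surface of genus $3$ with four punctures. Its limit $Y_0$ is a double cover of the affine conic $S$ branched at eight points. The closures of the curves $Y_s$ form the classical family of plane quartics with a hyperelliptic limit.

Proposition \ref{relation} gives two vanishing paths whose vanishing cycles are isotopic simple closed curves, and Proposition \ref{implant} shows that the corresponding meridians are different. The resulting element $j(\kappa)$ has linking number zero with the discriminant. It is thus of a different kind from the elements detected in \cite{PS}, where the argument rests on that linking number. No lower bound of $7$ on the genus is needed. For example, Theorem \ref{local} applies to $x_1^4+x_2^4$, whose Milnor fiber is the surface $F_{4,4}$ of \cite{AA}.

\begin{thebibliography}{AGV}

\bibitem[AC]{AC} N. A'Campo, \emph{Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes I}, Math. Ann. \textbf{213} (1975).

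\bibitem[AA]{AA} B. Acu and R. Avdek, \emph{Symplectic mapping class group relations generalizing the chain relation}, arXiv:1412.3789.

\bibitem[Ar]{Ar} V. I. Arnold, \emph{Some remarks on symplectic monodromy of Milnor fibrations}, The Floer Memorial Volume, Progr. Math. 133, Birkh\"auser, 1995.

\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps, Volume II}, Birkh\"auser, 1988.

\bibitem[BT]{BT} C. Brav and H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011).

\bibitem[CT]{CT} J. A. Carlson and D. Toledo, \emph{Discriminant complements and kernels of monodromy representations}, Duke Math. J. \textbf{97} (1999).

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[DL]{DL} I. Dolgachev and A. Libgober, \emph{On the fundamental group of the complement to a discriminant variety}, Lecture Notes in Math. 862, Springer, 1981.

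\bibitem[Do]{Do} S. K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, Mathematics: Frontiers and Perspectives, AMS, 2000.

\bibitem[Gi]{Gi} A. B. Givental, \emph{Twisted Picard--Lefschetz formulas}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem[Ha]{Ha} R. Harris, \emph{The kernel of the monodromy of the universal family of degree $d$ smooth plane curves}, preprint, 2019.

\bibitem[Ke]{Ke} A. Keating, \emph{On symplectic stabilisations and mapping classes}, Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem[KS]{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Mo]{Mo} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975).

\bibitem[OS]{OS} J. C. Ottem and S. Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020).

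\bibitem[PV]{PV} B. Perron and J.-P. Vannier, \emph{Groupe de monodromie g\'eom\'etrique des singularit\'es simples}, Math. Ann. \textbf{306} (1996).

\bibitem[PS]{PS} P. Portilla Cuadrado and N. Salter, \emph{Vanishing cycles, plane curve singularities, and framed mapping class groups}, Geom. Topol. \textbf{25} (2021); arXiv:2004.01208.

\bibitem[QW]{QW} Y. Qiu and J. Woolf, \emph{Contractible stability spaces and faithful braid group actions}, Geom. Topol. \textbf{22} (2018).

\bibitem[Se1]{Se1} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000).

\bibitem[Se2]{Se2} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[ST]{ST} G. C. Shephard and J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954).

\bibitem[SS]{SS} N. Sheridan and I. Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. \textbf{33} (2020).

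\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972).

\bibitem[Wa]{Wa} B. Wajnryb, \emph{Artin groups and geometric monodromy}, Invent. Math. \textbf{138} (1999).

\bibitem[Wu]{Wu} W. Wu, \emph{Exact Lagrangians in $A_n$-surface singularities}, Math. Ann. \textbf{359} (2014).

\end{thebibliography}

\end{document}
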